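# A Relatively Complete Calculus for Nonlinear Probabilistic Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study probabilistic circuits with arbitrary semialgebraic gates, including multiplication, division, roots and comparisons. These circuits can sample from Gaussian, Gamma, Beta and similar distributions, and can condition on data. We prove that every equivalence between them follows from linearity, change of variables and the fundamental theorem of calculus, together with the values of finitely many integrals without parameters. The underlying theorem is a relative form of the Kontsevich–Zagier period conjecture, for exponential integrals with any number of real parameters. We also reduce circuit equivalence effectively to the equality of two numbers.

## 1 Introduction

Mixture models used in practice are rarely linear. Variances are random, mixture weights have priors, components are selected by continuous covariates, and the whole model is conditioned on data. Identities between such models include conjugacy laws, the representation of Student and Laplace distributions as scale mixtures, and the reparametrisations used by samplers. Each is proved by its own manipulation of integrals. We ask whether a fixed list of manipulations proves them all.

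Complete equational theories exist for discrete circuits [6, 18], linear Gaussian circuits [22] and the Beta–Bernoulli process [20]. Stein and Staton treat exact conditioning in the linear Gaussian setting [21]. Torres-Ruiz, Piedeleu, Silva and Zanasi [23] combine discrete and Gaussian circuits, and propose conditioning and non-Gaussian components as the next goals. Their proof reads the parameters of a normal form off the distribution. This method has no evident extension once random variables can be multiplied: densities then include Bessel functions, elliptic integrals and many functions without a name.

Our main result is a sound and relatively complete calculus for all loop-free circuits built from semialgebraic gates and weights of the form $We^{-g}$, with $W$ and $g$ semialgebraic. Three of its four axioms are the rules that Kontsevich and Zagier [16] conjectured to explain all identities between periods. The fourth replaces an integral without parameters by its value. The precise statements are Theorems 7 and 11.

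The result has three qualifications.

- Completeness is relative to numerical facts. An effective calculus that was complete outright would decide whether two bounded semialgebraic sets have the same volume, which is open [16].
- The axioms are schemes on integrals, joined to circuits by one extensionality rule. They are not a finite list of local diagram equations.
- Derivations may pass through complex-valued integrands.

The main technical difficulty is the following. A family of integrals satisfies a linear differential system, so it vanishes as soon as finitely many initial values do. But uniqueness for differential equations is not one of our axioms. We derive the required instances by integrating the same forms over additional complex cycles and applying Cramer's rule.

For ordinary periods, without exponentials, a relative period conjecture was proved by Ayoub [2] for Laurent series in one parameter. Motivic forms are due to Ayoub and Nori; see also Bakker and Tsimerman [3]. From that setting we borrow two ideas: horizontal classes are constant, and determinants have finite monodromy (compare [1]). We know of no earlier version for exponential integrals, which Gaussians require. We also use Belkale and Brosnan's treatment of convergence [4] and Brieskorn's argument for rational exponents [7]. Proving identities by differential equations is Zeilberger's holonomic method [24]. It is applied to volumes in [17], while [9] evaluates probabilistic programs by cell decomposition.

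**Outline.** Section 2 collects the background. Sections 3 and 4 give the syntax and semantics, and Section 5 the equational theory. Section 6 proves completeness, with three technical proofs deferred to the appendices. Section 7 concludes.

## 2 Background on Probability and Periods

### 2.1 Kernels

A kernel is *s-finite* if it is a countable sum of kernels of bounded mass. These kernels compose by integration and form a symmetric monoidal category [19]. We call a kernel *finite* if it has finite mass at each input, with no uniform bound required.

### 2.2 Semialgebraic chains

Semialgebraic sets may have arbitrary real coefficients. A complex-valued function is semialgebraic if its real and imaginary parts are. We use cylindrical decomposition into smooth cells, each semialgebraically homeomorphic to some $\mathbb R^m$.

We also use *Hardt's theorem* [5, Section 9.3]. Given a continuous semialgebraic map $Y\to X$ and finitely many semialgebraic subsets of $Y$, the base $X$ has a finite partition into cells over each of which $Y$ is semialgebraically a product, compatibly with the subsets.

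A *$q$-chain* in $\mathbb R^N$ is a finite complex linear combination of oriented $q$-dimensional semialgebraic manifolds, up to subdivision and sets of lower dimension. Its support is closed and may be unbounded. Chains have boundaries, which are preserved by semialgebraic homeomorphisms of supports [11].

A continuous semialgebraic function $f$ *confines* a closed set if $\operatorname{Re}f$ is proper and bounded below on it. If $f$ confines the support of $\Gamma$, then $\int_\Gamma e^{-f}\eta$ converges absolutely for every continuous semialgebraic form $\eta$ defined near the support. Indeed, on the part where $\operatorname{Re}f\le T$, the diameter, the volume and the size of $\eta$ are all polynomially bounded in $T$.

### 2.3 Exponential periods

Let $V$ be a smooth affine variety of dimension $n$ in characteristic zero, $D$ a simple normal crossings divisor, and $r$ a regular function. Write $\Omega^\bullet(V,D)$ for the regular forms that pull back to zero on every component of $D$. Put
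$$d_r\eta=d\eta-dr\wedge\eta,\qquad H(V,D,r)=\Omega^n(V)\big/d_r\Omega^{n-1}(V,D).$$
Over $\mathbb C$, embed $V$ as a closed subvariety of $\mathbb C^N$. A *cycle* is an $n$-chain in $V(\mathbb C)$, confined by $r$, with boundary in $D$. We need three known results.

**Fact A.** *Over $\mathbb C$, the space $H(V,D,r)$ is finite-dimensional. For every nonzero class $[\eta]$ there is a cycle $\Sigma$ with $\int_\Sigma e^{-r}\eta\neq0$.*

This is the perfectness of the pairing with rapid decay homology [13, 14]. The version for pairs follows by the long exact sequences [10]. Semialgebraic representatives are constructed in [8].

**Fact B** [14]. *Let $t,r$ be regular functions on a smooth affine complex variety $V$. Off a finite subset of the $t$-line, the solutions of the Gauss–Manin connection on $H^j(\Omega^\bullet(V_t),d_r)$ are given by the rapid decay homology of the fibres. This local system is defined over $\mathbb Q$, so its monodromy eigenvalues are algebraic numbers.*

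**Fact C** (Gelfond–Schneider). *If $\alpha$ and $e^{2\pi i\alpha}$ are both algebraic, then $\alpha\in\mathbb Q$.*

## 3 String diagrammatic syntax

As in [23], wires have colour $\mathsf B$ or $\mathsf R$. A word $v$ of colours denotes a product $X_v$ of copies of $\{0,1\}$ and $\mathbb R$. *Circuits* are the morphisms of the free two-coloured prop on these generators:

- a gate $\varphi:v\to w$ for every semialgebraic map $X_v\to X_w$;
- $\mathsf{leb}:\varepsilon\to\mathsf R$, which draws from Lebesgue measure;
- $\mathsf{score}:\mathsf R\to\varepsilon$, which multiplies the weight of a run by $|x|$;
- $\mathsf{decay}:\mathsf R\to\varepsilon$, which multiplies it by $e^{-x}$.

Copying, discarding, Boolean operations and if-then-else are gates. We write diagrams as straight-line programs, naming their wires.

**Example 1.** The two samplers of [23] are
$$\begin{aligned}
\mathsf{normal}&:=\ z\leftarrow\mathsf{leb};\ \mathsf{score}((2\pi)^{-1/2});\ \mathsf{decay}(z^2/2);\ \mathsf{return}\ z,\\
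\mathsf{flip}(p)&:=\ u\leftarrow\mathsf{leb};\ \mathsf{score}(1_{0<u<1});\ \mathsf{return}\ [u<p].
\end{aligned}$$
The bias $p$ may now be a wire. Gamma, inverse Gamma, Beta, Dirichlet and Student distributions with fixed rational shape parameters are defined in the same way. Boolean evidence $b$ is imposed by $\mathsf{score}(b)$. A datum $y$ is observed under $\mathcal N(\mu,\sigma^2)$ by
$$\mathsf{score}\big(1/(\sigma\sqrt{2\pi})\big);\ \mathsf{decay}\big((y-\mu)^2/2\sigma^2\big).$$
So the syntax includes Bayesian Gaussian mixtures with unknown weights, means and variances.

## 4 Semantics

Gates denote Dirac kernels, and the other generators denote the kernels described above. This extends to a symmetric monoidal functor $[\![\cdot]\!]$ into s-finite kernels. A circuit is *finite* if its kernel is.

Every circuit has a *seed form* $(W,g,P)$. These are semialgebraic functions of the input $x$ and a seed $z\in\mathbb R^n$, with $W\ge0$ and $g$ real. For the four kinds of generator they are
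$$(1,0,\varphi(x)),\qquad(1,0,z),\qquad(|x|,0,\bullet),\qquad(1,x,\bullet).$$
Composites use disjoint seeds. Sequential composition gives
$$\big(W\cdot W'(P,z'),\ g+g'(P,z'),\ P'(P,z')\big),$$
and parallel composition gives $(WW',g+g',(P,P'))$. By induction and Tonelli's theorem,
$$[\![c]\!](A\mid x)=\int_{\mathbb R^n}1_A(P(x,z))\,W(x,z)\,e^{-g(x,z)}\,dz. \tag{1}$$

## 5 Equational Theory

Let $X$ be a semialgebraic set. An *integral over $X$* is a symbol $[W,f]$, where $W,f:X\times\mathbb R^n\to\mathbb C$ are semialgebraic, $n\ge0$, and $\int We^{-f}dz$ converges absolutely for each $x\in X$. This function of $x$ is its *value*.

An *expression* is a formal complex linear combination of integrals. It has *real exponents* if every $f$ in it is real-valued. It is *closed* if it does not involve $x$. Expressions are multiplied using disjoint integration variables:
$$[W,f]\cdot[W',f']=[WW',f+f'].$$
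Let $\equiv$ be the linear equivalence generated by the following axioms. Every symbol appearing in an instance must be an integral.

> **E1 (linearity).** $[aW+bW',f]\equiv a[W,f]+b[W',f]$ for $a,b\in\mathbb C$. Also $[W,f]\equiv[W',f']$ if, for every $x$ and almost every $z$, either $W=W'=0$ or $(W,f)=(W',f')$.
>
> **E2 (change of variables).** Let $\varphi_x:O_x\to O'_x$ be a semialgebraic family of $C^1$ diffeomorphisms between open sets, with $W(x,\cdot)$ zero off $O'_x$. Then
> $$[W,f]\equiv\big[1_O\,(W\circ\varphi)\,|\det D_z\varphi|,\ f\circ\varphi\big].$$
>
> **E3 (Newton–Leibniz).** Write $z=(z',t)$. Let $\alpha<\beta$ be semialgebraic functions of $(x,z')$, possibly infinite, and let $G,f$ be semialgebraic and $C^1$ in $t\in(\alpha,\beta)$. Then
> $$\big[1_{\alpha<t<\beta}(\partial_tG-G\,\partial_tf),\ f\big]\equiv[G_\beta,f_\beta]-[G_\alpha,f_\alpha].$$
> At each end, either $G$ and $f$ have finite limits, which are the values used on the right, or $\operatorname{Re}f\to+\infty$, and both values are taken to be $0$.
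>
> **E4 (constants).** If $E_0$ is closed and has value $\kappa$, then $E_0\cdot E\equiv\kappa E$.

Axiom E1 splits a sample space into cases and discards null events. Axiom E2 reparametrises the seed, and includes the rotation invariance of Gaussians. Axiom E3 integrates out a variable with a known antiderivative. Axiom E4 supplies numbers only, and says nothing about dependence on inputs.

For a finite circuit $c:v\to w$ with seed form $(W,g,P)$, define
$$F_c=[W\cdot1_{P\le y},\ g].$$
This is an integral over the pairs $(x,y)\in X_v\times\mathbb R^{|w|}$, with the order taken coordinatewise. Our one inference rule is *extensionality*: from $F_c\equiv F_d$, conclude $\vdash c=d$.

**Example 2.** For $x>0$, let $J=\int_0^\infty e^{-t^2-x^2/4t^2}dt$. Up to a constant, this is the density of a centred Gaussian with exponentially distributed variance. By E2 with $t\mapsto x/2t$, inserting the factor $x/2t^2$ does not change $J$. Then E1, E2 with $u=t-x/2t$, and E4 give
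$$2J\equiv\int_0^\infty\Big(1+\frac{x}{2t^2}\Big)e^{-(t-x/2t)^2-x}dt\equiv e^{-x}\int_{\mathbb R} e^{-u^2}du\equiv\sqrt\pi\,e^{-x}.$$
This identifies the scale mixture as a Laplace distribution.

**Lemma 3.** *Expressions over $X$ modulo $\equiv$ form a commutative $\mathbb C$-algebra. Derivations are preserved by semialgebraic substitution of parameters. If $E\equiv0$ over each piece of a finite semialgebraic partition of $X$, then $E\equiv0$ over $X$.*

*Proof.* Integration variables can be permuted by E2. Up to such permutations, an instance of an axiom remains one after multiplication by an integral, substitution of parameters, or extension by zero. Finally, E1 writes $E$ as the sum of its restrictions to the pieces. ∎

**Theorem 4 (Soundness).** *Equivalent expressions have the same value. If $\vdash c=d$, then $[\![c]\!]=[\![d]\!]$.*

*Proof.* The axioms are standard properties of absolutely convergent integrals. In E3, if $\operatorname{Re}f\to+\infty$, then $G$ is polynomially bounded in $\operatorname{Re}f$, so $Ge^{-f}\to0$. By (1), the value of $F_c$ is the distribution function of $[\![c]\!](\cdot\mid x)$, which determines a finite measure. ∎

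We will need a derived rule. Let $\Gamma_x$ be a semialgebraic family of chains. Let $\eta_x$ and $f_x$ be semialgebraic families of $C^1$ forms and functions near their supports, with $f_x$ confining $\Gamma_x$. Parametrising cells by coordinates turns $\int_{\Gamma_x}e^{-f_x}\eta_x$ into an expression $\langle\Gamma,\eta,f\rangle$. By E1 and E2, its class does not depend on the parametrisation, and it depends on $\eta$ only through the pullback to the cells.

**Lemma 5 (Stokes).** $\langle\Gamma,d_f\eta,f\rangle\equiv\langle\partial\Gamma,\eta,f\rangle$.

The proof is in Appendix A.

## 6 Completeness

The proof has three stages. We first rewrite an expression as the integral of an algebraic form over a moving cycle. We then attach to the form a differential system whose determinant has an explicit inverse. Finally, we use that inverse to turn the vanishing of the integral into a derivation.

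**Definition 6.** A *model* consists of a finitely generated field $k\subset\mathbb R$ and a tuple $(U,D,r,\omega)$ over $K=k(x_1,\dots,x_m)$. Here $U$ is smooth and affine of dimension $n$, $D$ is a simple normal crossings divisor, $r$ is a regular function, and $\omega$ is a regular $n$-form.

We spread these data out over an affine Zariski open set $B\subset\mathbb A^m_k$, keeping the same names. Thus $U$ is closed in $B\times\mathbb A^N$ and smooth over $B$, and $D$ has relative normal crossings. We may shrink $B$ finitely many times.

A *trivialisation* over a cell $C\subset B(\mathbb R)$, based at $x_0\in C$, is a semialgebraic homeomorphism
$$\tau:C\times U_{x_0}(\mathbb C)\to U(\mathbb C)|_C$$
over $C$ that preserves $D$ and is the identity at $x_0$. We require that $r$ confine $\tau(C'\times\Sigma)$ whenever it confines the closed semialgebraic set $\Sigma$ and $C'\subset C$ is compact and semialgebraic. For a cycle $\Sigma$ we write $\Sigma(x)=\tau(x,\Sigma)$.

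Our goal is the following theorem.

**Theorem 7 (Relative period theorem).** *Let $E$ be an expression with real exponents over a semialgebraic set $X$. If its value is zero at every point of $X$, then $E\equiv0$.*

The first two stages are given by the next two propositions, proved in Appendix B.

**Proposition 8 (Normal form).** *Let $E$ have real exponents, over an open set $X\subset\mathbb R^m$. There are a model and finitely many disjoint open cells $C\subset X\cap B(\mathbb R)$ that cover $X$ up to a set of lower dimension, with the following property. For each $C$ and any $x_0\in C$, there are a trivialisation based at $x_0$ and a cycle $\Sigma_0$ such that $E\equiv\langle\Sigma_0(x),\omega,r\rangle$ over $C$.*

The conclusion survives shrinking $B$, after subdividing the cells.

**Proposition 9 (Differential system).** *Suppose that $[\omega]\ne0$ in the $K$-vector space $H(U,D,r)$. After shrinking $B$, there are forms $\omega_1,\dots,\omega_s\in\Omega^n(U,D)$ on the total space, and an $s\times s$ matrix $A=\sum_jA^jdx_j$ of regular 1-forms on $B$, such that:*

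1. *the fibrewise classes $[\omega_a]$ are linearly independent over $K$, and $\omega_1$ restricts to $\omega$;*
2. *$d_r\omega_a=\sum_bA_{ab}\wedge\omega_b$, modulo forms containing two factors $dx_i,dx_j$;*
3. *for each $a>1$ there are $b<a$ and $j$ such that row $b$ of $A^j$ is the $a$-th unit vector;*
4. *$\operatorname{tr}A=d\rho+\sum_i\alpha_i\,dp_i/p_i$, where $\rho$ is regular on $B_{\mathbb C}$, the polynomials $p_i$ have no zeros there, and every $\alpha_i$ is rational.*

Part 4 is what keeps the argument inside the calculus. A cell $C$ is simply connected, so each $p_i^{-\alpha_i}$ has a smooth branch on it. That branch is semialgebraic because $\alpha_i$ is rational. Hence
$$\epsilon=\Big[\prod_ip_i^{-\alpha_i},\ \rho\Big]$$
is an integral over $C$ with no integration variables. Its value is nowhere zero.

**Lemma 10 (Determinants are constant).** *In this setting, fix a trivialisation over $C$ and any cycles $\Sigma_1,\dots,\Sigma_s$. The expression*
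$$G(x)=\epsilon\cdot\det\big(\langle\Sigma_b(x),\omega_a,r\rangle\big)_{a,b=1}^s$$
*is equivalent to the closed expression $G(x_0)$.*

*Proof.* Work on the $s$-fold fibre power of $U(\mathbb C)$ over $C$. Let $r_b$ be the function $r$ on the $b$-th factor, and put
$$f=\rho+\sum_br_b,\qquad
\Theta=\prod_ip_i^{-\alpha_i}\sum_{\pi\in S_s}\operatorname{sgn}(\pi)\,
\mathrm{pr}_1^*\omega_{\pi(1)}\wedge\dots\wedge\mathrm{pr}_s^*\omega_{\pi(s)}.$$
Expanding the determinant gives
$$G(x)\equiv\langle\Sigma_1(x)\times\dots\times\Sigma_s(x),\Theta,f\rangle.$$
We compute $d_f\Theta$ modulo forms containing two $dx$ factors. By Proposition 9(2), the alternating sum contributes $\operatorname{tr}A\wedge\Theta$. The prefactor and $\rho$ contribute $-(d\rho+\sum_i\alpha_i\,dp_i/p_i)\wedge\Theta$. These cancel by Proposition 9(4).

Choose a continuous semialgebraic map $\gamma:C\times[0,1]\to C$ with $\gamma(x,0)=x_0$ and $\gamma(x,1)=x$. Let $\Gamma_x$ be the image of $[0,1]\times\Sigma_1\times\dots\times\Sigma_s$ under
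$$(t,\sigma_1,\dots,\sigma_s)\mapsto
\big(t,\ \tau(\gamma(x,t),\sigma_1),\dots,\tau(\gamma(x,t),\sigma_s)\big).$$
By the definition of a trivialisation, $f$ confines $\Gamma_x$. On $\Gamma_x$ the base coordinates depend only on $t$, so $d_f\Theta$ pulls back to zero.

The boundary of $\Gamma_x$ is the product cycle over $x$, minus the product cycle over $x_0$, plus a chain on which some factor lies in $D$. On that last chain $\Theta$ pulls back to zero. Lemma 5 therefore gives $G(x)-G(x_0)\equiv0$. ∎

*Proof of Theorem 7.* We use induction on $m=\dim X$. By Lemma 3 we may treat cells separately and take $X$ open in $\mathbb R^m$. For $m=0$, apply E4.

Otherwise take the model of Proposition 8, and apply Proposition 9 if $[\omega]\neq0$. By induction it suffices to treat one open cell $C$. Choose $x_0\in C$ with coordinates algebraically independent over $k$.

If $[\omega]=0$, then after shrinking $B$ we have $\omega=d_r\eta$ on the fibres, with $\eta$ vanishing on $D$. Lemma 5 gives $E\equiv0$. So assume that $[\omega]\ne0$.

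*Step 1: the initial values vanish.* Let $v_a(x)$ be the value of $\langle\Sigma_0(x),\omega_a,r\rangle$. Sweep $\Sigma_0$ along a segment $\gamma$ in $C$. Stokes' formula, Proposition 9(2) and Fubini's theorem give
$$v(\gamma(1))-v(\gamma(0))=\int_\gamma Av. \tag{2}$$
Thus $\partial_jv=A^jv$. By hypothesis $v_1=0$ on $C$. By Proposition 9(3), each later $v_a$ is a partial derivative of an earlier one. Hence $v=0$ on $C$.

*Step 2: auxiliary cycles.* Evaluation at $x_0$ embeds $K$ into $\mathbb C$, and $H$ commutes with field extension. So the classes $[\omega_a]$ remain independent on the fibre over $x_0$. By Fact A there are cycles $\Sigma_1,\dots,\Sigma_s$ in that fibre with
$$\det\Big(\int_{\Sigma_b}e^{-r}\omega_a\Big)_{a,b=1}^s\ne0.$$

*Step 3: the minors.* Consider the $s\times(s+1)$ matrix of expressions
$$Z_{ab}=\langle\Sigma_b(x),\omega_a,r\rangle,\qquad 1\le a\le s,\quad 0\le b\le s.$$
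Let $G_b$ be $\epsilon$ times the minor that omits column $b$. By Lemma 10 and E4, each $G_b$ is equivalent to its numerical value at $x_0$.

By Step 2, $G_0\equiv\kappa$ for some $\kappa\ne0$. For $b\ge1$ the minor contains column $0$, whose values vanish by Step 1. So $G_b\equiv0$ for $b\ge1$.

*Step 4: Cramer's rule.* Put a second copy of the first row on top of $Z$. The resulting square matrix has determinant zero in the commutative algebra of Lemma 3. Expand along the new row and multiply by $\epsilon$:
$$0\equiv\sum_{b=0}^s(-1)^bZ_{1b}\,G_b\equiv\kappa Z_{10}\equiv\kappa E.$$
Since $\kappa\neq0$, we conclude that $E\equiv0$. ∎

**Theorem 11 (Completeness).** *For finite circuits $c,d:v\to w$, if $[\![c]\!]=[\![d]\!]$ then $\vdash c=d$.*

*Proof.* The expression $F_c-F_d$ has real exponents and value zero. Apply Theorem 7 and extensionality. ∎

Equality of normalised posteriors is covered too. If $M_c$ and $M_d$ are the integrals for the total masses, assumed nonzero, apply Theorem 7 to $M_dF_c-M_cF_d$.

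Call a circuit *algebraic* if its gates are defined over the real algebraic numbers. Normalising constants such as $\sqrt{2\pi}$ are masses of algebraic circuits, so they can be cleared from both sides of an equation.

**Corollary 12.** *From finite algebraic circuits $c,d$ one can compute finite algebraic circuits $c_0,d_0:\varepsilon\to\varepsilon$ such that $[\![c]\!]=[\![d]\!]$ if and only if $c_0$ and $d_0$ have the same mass.*

*Proof.* Apply Proposition 8 to $F_c-F_d$, and recursively to the cells of lower dimension. Its construction is effective. Cell decomposition and resolution of singularities are algorithmic. The trivialisation of the compactification in Appendix B can be found by enumeration, since being one is a first-order property.

Next enumerate forms and matrices until Proposition 9(2) and (3) hold, with $\omega_1$ restricting to $\omega$. Independence is not needed here. The search ends by the construction in Appendix B; if $[\omega]=0$, one can take $s=1$ and $A=0$.

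Choose an algebraic point $x_C$ in each resulting cell. By (2), Proposition 9(3) and uniqueness for linear differential equations, the value of $F_c-F_d$ vanishes on $C$ exactly when all $v_a(x_C)$ vanish. These are real numbers given by closed expressions with real exponents and algebraic data. So is the sum of their squares, over all $a$ and all cells, including the points. Collecting its positive and negative terms gives $c_0$ and $d_0$. ∎

## 7 Conclusions

Linearity, change of variables and the fundamental theorem of calculus prove every equivalence between finite nonlinear circuits, once numerical constants are given. For algebraic circuits, deciding equivalence is exactly as hard as comparing the masses of two circuits without inputs or outputs. That remaining problem is the equality problem for these exponential periods, and we do not solve it.

Two questions about the calculus remain. The auxiliary cycles introduce complex exponents, and we do not know whether real ones suffice. We also do not know whether the schemes can be replaced by local diagram equations in a suitable signature.

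Poisson sampling, suggested in [23], lies outside our language. Together with multiplication and a test for zero, it makes equivalence undecidable by Matiyasevich's theorem [12]. Indeed, the event that a polynomial vanishes at independent Poisson variables has probability zero exactly when the polynomial has no root in the natural numbers.

## A Appendix to Section 5

*Proof of Lemma 5.* Let $\Gamma$ have dimension $q$. By linearity and a permutation of coordinates, assume that $\eta=a\,dw_1\wedge\dots\wedge dw_{q-1}$. Write $p=(w_1,\dots,w_{q-1})$. Take a cylindrical decomposition in the order $x,w_1,\dots,w_N$. By Lemma 3 and additivity of the boundary, we may assume that $\Gamma$ is one oriented cell.

If $p(\Gamma_x)$ has dimension less than $q-1$, so does the image of its closure. Both forms then pull back to zero, and E1 applies.

Otherwise $\Gamma_x$ is a graph over a band $\{p\in O_x,\ \alpha<t<\beta\}$, where $t$ is one further coordinate. Up to the orientation sign, the left side of the lemma is
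$$[\,\partial_ta-a\,\partial_tf,\ f\,]$$
restricted to this band. As $t$ approaches an end, the point of $\Gamma_x$ either converges or leaves every compact set. In the first case $a$ and $f$ have finite limits. In the second, $\operatorname{Re}f\to+\infty$ by confinement. So E3 gives the difference of the integrals over the two graphs of finite limit points. These converge because the graphs lie in the support of $\Gamma_x$.

A semialgebraic family of continuous paths is jointly continuous off a parameter set of lower dimension. Thus, off such a set of values of $p$, the closure of $\Gamma_x$ is the band with these graphs attached, and their signed sum is $\partial\Gamma_x$. Over the exceptional set, $\eta$ pulls back to zero. The result is therefore $\langle\partial\Gamma,\eta,f\rangle$. ∎

## B Appendix to Section 6

*Proof of Proposition 8.*

**Reduction to volumes.** By E1, we may assume that every integrand has $W\ge0$. By E3, replace $W$ by $\int_0^Wdu$ and $e^{-f}$ by $\int_f^\infty e^{-r}dr$. Add variables ranging over $(0,1)$ to equalise dimensions. This gives
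$$E\equiv\sum_\ell c_\ell\,[1_{S_\ell},r],$$
where $S_\ell\subset X\times\mathbb R^n$ and $r$ is the first coordinate of $\mathbb R^n$.

Choose a nonzero polynomial $h(x,z)$ vanishing on the frontiers of all $S_\ell$. Discard the parameters with $h(x,\cdot)=0$, and remove $\{h=0\}$ by E1. Each fibre $S_{\ell,x}$ is now a union of components of $\{h(x,\cdot)\neq0\}$.

The function $r$ is bounded below on $S_{\ell,x}$. Otherwise its slices for all sufficiently negative $r$ would be nonempty and open. By semialgebraicity they would contain balls of radius at least a fixed negative power of $|r|$, and the integral would diverge.

**The model.** Let $k$ be generated by the coefficients of $h$. Over $K$, put $Y=\mathbb A^1\times\mathbb P^{n-1}$, with $r$ the coordinate on the first factor. Let $H_0$ be the union of the closure of $\{h=0\}$ and the divisor at infinity.

By Hironaka's theorem there is a projective morphism $Y'\to Y$, with $Y'$ smooth, which is an isomorphism off $H_0$ and under which the preimage $D'$ of $H_0$ has simple normal crossings. Let $\omega$ be the pullback of $dz_1\wedge\dots\wedge dz_n$. Its zeros and poles lie on $D'$. Let $Z'$ be the union of its polar components.

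Embed $Y'$ as a closed subvariety of $\mathbb A^1\times\mathbb P^L$. Cut out $Z'$ by polynomials $u_i$ that are homogeneous of one positive degree in the projective coordinates. Define
$$U=\Big\{\sum_iu_i^2\ne0\Big\}\subset Y',\qquad D=D'\cap U.$$
Then $U$ is affine and $\omega$ is regular on it. After spreading out, $U_x$ contains every real point of $Y'_x\setminus Z'_x$, for all $x\in B(\mathbb R)$.

**The cycle.** Lift $S_{\ell,x}$ to $Y'_x(\mathbb R)$ and take its closure. The function $r$ is proper and bounded below on this closure, whose boundary lies in $D'_x$.

We claim that the closure avoids $Z'_x$. At any of its points, choose real local coordinates $y_i$ in which $D'_x$ is a union of coordinate hyperplanes. The lifted set contains a full local orthant, and
$$\omega=(\text{unit})\cdot\prod_iy_i^{e_i}\,dy.$$
Absolute convergence forces every $e_i\ge0$, which proves the claim. So the lifts define a cycle $\Delta_x$ in $U_x$, with coefficients $c_\ell$, and E2 gives $E\equiv\langle\Delta,\omega,r\rangle$.

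**The trivialisation.** Embed $U(\mathbb C)|_{B(\mathbb R)}$ by
$$(x,w)\mapsto\Big(x,\ \frac{w}{1+|w|},\ \frac{\operatorname{Re}r}{1+|\operatorname{Re}r|}\Big).$$
Let $\overline U$ be the closure of the image over $B(\mathbb R)$, and let $\bar r$ be its last coordinate. Then $\overline U$ is proper over $B(\mathbb R)$. A closed subset of $U(\mathbb C)$ lying over a compact set of parameters is confined by $r$ exactly when its closure lies in $U(\mathbb C)\cup\{\bar r=1\}$.

Apply Hardt's theorem to $\overline U$, compatibly with $U(\mathbb C)$, $D(\mathbb C)$, $\{\bar r=1\}$ and the lifts of the $S_\ell$. Over each open cell, normalise the product structure to be the identity at $x_0$. By the preceding criterion and compactness, its restriction to $U(\mathbb C)$ is a trivialisation.

It carries each $S_{\ell,x_0}$ to $S_{\ell,x}$. It preserves orientation because the cell is connected. Hence $\Sigma_0=\Delta_{x_0}$ satisfies $\Sigma_0(x)=\Delta_x$. ∎

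*Proof of Proposition 9.*

**The system.** The space $M=H(U,D,r)$ is finite-dimensional over $K$ by Fact A. It carries the integrable Gauss–Manin connection, defined as in [15]. Since $U$ is affine and $D$ has relative normal crossings, a fibrewise form vanishing on $D$ lifts to such a form on the total space. For a lift $\tilde\eta$ of an $n$-form $\eta$, write
$$d_r\tilde\eta=\sum_jdx_j\wedge\beta_j,\qquad\beta_j\in\Omega^n(U,D).$$
Then $\nabla_j[\eta]=[\beta_j]$.

Start with the class $[\omega]$. While the span of the chosen classes is not stable under all $\nabla_j$, add a derivative of a chosen class that lies outside the span. This process ends with independent classes, having lifts $\tilde\omega_1,\dots,\tilde\omega_s$, and a connection matrix $A$. Parts 1 and 3 hold.

After shrinking $B$, the forms $\beta_{aj}$ associated with $\tilde\omega_a$ satisfy
$$\beta_{aj}=\sum_bA^j_{ab}\tilde\omega_b+d_r\eta_{aj}$$
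modulo forms containing a $dx$ factor, for some $\eta_{aj}\in\Omega^{n-1}(U,D)$. Set
$$\omega_a=\tilde\omega_a+\sum_jdx_j\wedge\eta_{aj}.$$
This does not change the restriction to fibres. Since $d_r(dx_j\wedge\eta)=-dx_j\wedge d_r\eta$, part 2 follows.

**The trace.** Take $B$ to be the complement of a hypersurface, with irreducible equations $p_i$ over $\bar k\subset\mathbb C$. Integrability makes $\operatorname{tr}A$ closed. The first algebraic de Rham cohomology of $B_{\bar k}$ is spanned by the forms $dp_i/p_i$. Thus
$$\operatorname{tr}A=d\rho+\sum_i\alpha_i\frac{dp_i}{p_i},\qquad\alpha_i\in\bar k,$$
with $\rho$ regular on $B_{\bar k}$. It remains to show that each $\alpha_i$ is rational.

Suppose that $p_i$ involves $x_1$, renumbering if necessary. Let $\iota$ be any embedding of an algebraic closure of $k(x_2,\dots,x_m)$ into $\mathbb C$. It turns our family into a complex family over an open subset of the $x_1$-line. The residue of $\operatorname{tr}A$ at a root of $p_i$ becomes $\iota(\alpha_i)$. By Liouville's formula, the monodromy of $dv=Av$ around that root has determinant $e^{2\pi i\,\iota(\alpha_i)}$. Since $A$ describes a subconnection of $M$, this number is a product of monodromy eigenvalues of the solution system of $M$.

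Consider the exact sequence of fibrewise complexes
$$0\to\Omega^\bullet(U,D)\to\Omega^\bullet(U)\to
\bigoplus_j\Omega^\bullet(D_j)\to
\bigoplus_{j<l}\Omega^\bullet(D_j\cap D_l)\to\cdots,$$
where the $D_j$ are the components of $D$ and every differential is $d_r$. It exhibits $M$ as an iterated extension of subquotients of the connections in Fact B. Those eigenvalues are therefore algebraic. So $e^{2\pi i\,\iota(\alpha_i)}$ is algebraic for every $\iota$.

If $\alpha_i$ were transcendental, we could choose $\iota(\alpha_i)$ to be any transcendental complex number. But only countably many $\alpha$ make $e^{2\pi i\alpha}$ algebraic. Hence $\alpha_i$ is algebraic, and Fact C gives $\alpha_i\in\mathbb Q$. ∎
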